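\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[unicode]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\CP{\mathbb{CP}}
\def\U{\mathrm U}\def\SU{\mathrm{SU}}\def\SO{\mathrm{SO}}\def\Spin{\mathrm{Spin}}
\def\B{\mathcal B}\def\M{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cJ{\mathcal J}
\def\cN{\mathcal N}\def\cS{\mathcal S}
\def\t{\times}\def\ot{\otimes}\def\op{\oplus}\def\ra{\rightarrow}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\io{\iota}\def\ka{\kappa}
\def\la{\lambda}\def\si{\sigma}\def\om{\omega}\def\ep{\epsilon}\def\La{\Lambda}
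\def\ge{\geqslant}\def\le{\leqslant}
\def\starU{(*_{\mathrm U})}
\DeclareMathOperator{\Sq}{Sq}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Non-orientable moduli spaces on compact\\ Calabi--Yau 4-folds and Spin(7)-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joyce and Upmeier proved that moduli spaces of coherent sheaves on Calabi--Yau 4-folds, and of $\Spin(7)$-instantons, are orientable if the underlying compact 8-manifold satisfies a condition $(*)$ on Steenrod squares. They left open whether $(*)$ can fail for a Calabi--Yau 4-fold, or for a manifold with holonomy $\Spin(7)$.

For unitary gauge groups we replace $(*)$ by a strictly weaker condition which is necessary and sufficient for orientability of the spaces of connections: the Euler form on $K^{-1}(X)$ must be even. We then show that special holonomy does not imply this condition. We construct a projective Calabi--Yau 4-fold with holonomy $\SU(4)$ which has non-orientable projective moduli schemes of stable sheaves in every virtual dimension, and a non-orientable moduli space of $\Spin(7)$-instantons. We also construct a compact 8-manifold with holonomy $\Spin(7)$ on which the condition fails.
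\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

Enumerative invariants of 8-manifolds with special holonomy are signed counts, and the signs come from orientations of moduli spaces. This paper is about whether the orientations exist. We consider three kinds of moduli space:
\begin{itemize}
\item[(a)] For a principal $G$-bundle $P$ over a compact spin 8-manifold $X$, the space $\B_P$ of all connections on $P$ up to gauge equivalence.
\item[(b)] When $X$ has a $\Spin(7)$-structure, the subspace $\M_P^{\Spin(7)}\subset\B_P$ of irreducible $\Spin(7)$-instantons.
\item[(c)] When $X$ is a Calabi--Yau 4-fold, the moduli stack $\M$ of objects of $D^b\coh(X)$, and the moduli schemes $\M_v^{\rm st}\subseteq\M_v^{\rm ss}$ of Gieseker stable and semistable sheaves with Chern character $v$. If $\M_v^{\rm st}=\M_v^{\rm ss}$ and this scheme is oriented, then Borisov--Joyce \cite{BoJo} and Oh--Thomas \cite{OhTh} give it a virtual class, from which DT4 invariants are defined.
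\end{itemize}
Here a Calabi--Yau 4-fold is a connected smooth projective 4-fold over $\C$ with trivial canonical bundle. Orientations in (a) induce orientations in (b) and (c).

Cao--Gross--Joyce \cite{CGJ} asserted that all three are always orientable, with $G=\U(m)$ or $\SU(m)$ in (a),(b). Joyce and Upmeier \cite{JoUp} found that this is false for (a) when $X=\SU(3)$. They recovered orientability in (a)--(c), for a list of groups which includes $\U(m)$ and $\SU(m)$, under the hypothesis
\begin{itemize}
\item[$(*)$] $\int_X\bar\al\cup\Sq^2(\bar\al)=0$ in $\Z_2$ for every $\al\in H^3(X,\Z)$.
\end{itemize}
See \cite[Th.s 1.3, 1.8 \& 1.10]{JoUp}. Throughout, a bar on a cohomology class denotes reduction mod 2. They asked whether $\M$ is orientable for a given Calabi--Yau 4-fold \cite[Question 13.3]{JoUp}, and whether any Calabi--Yau 4-fold or compact 8-manifold with holonomy $\Spin(7)$ violates $(*)$ \cite[Rem.~1.11(iii)]{JoUp}. Karpov \cite{Karp} has since extended their theory to noncompact Calabi--Yau 4-folds. He proves that moduli spaces of stable pairs are always orientable, and he gives a {\it noncompact\/} Calabi--Yau 4-fold whose stack of compactly supported complexes is not orientable. As far as we know, the compact case has remained open.

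Our first result finds the exact hypothesis in (a) for unitary groups. In \S\ref{s22} we define a symmetric bilinear {\it Euler form\/} $\chi:K^{-1}(X)\t K^{-1}(X)\ra\Z$.

\begin{thm}
\label{thmA}
Let\/ $X$ be a compact connected spin\/ $8$-manifold. The following are equivalent:
\begin{itemize}
\item[{\bf(a)}] $\B_P$ is orientable for all principal\/ $\U(m)$- and\/ $\SU(m)$-bundles $P\ra X,$ for all\/ $m$.
\item[{\bf(b)}] $\B_P$ is orientable for one principal\/ $\U(m)$- or\/ $\SU(m)$-bundle with\/ $m\ge4$.
\item[{\bf(c)}] $\chi(\be,\be)$ is even for all\/ $\be\in K^{-1}(X)$.
\item[{\bf(d)}] $X$ satisfies the condition
\begin{itemize}
\item[$\starU$] $\int_X\bar\al\cup\Sq^2(\bar\al)=0$ for every $\al\in H^3(X,\Z)$ such that\/ $\Sq^2(\bar\al)$ lifts to $H^5(X,\Z)$.
\end{itemize}
\end{itemize}
If these hold and\/ $X$ is a Calabi--Yau\/ $4$-fold, then $\M$ is orientable.
\end{thm}

\begin{rem}
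Condition $\starU$ is strictly weaker than $(*)$, as Example \ref{exG2} shows for $X=G_2/\SO(4)$. In contrast, $(*)$ itself is the exact condition for $G=E_8$, by \cite[Rem.~1.4(i)]{JoUp}. The equivalence of (a) and (d) could also be extracted from the bordism calculations in \cite{JoUp}. Our proof is independent of them, and uses only the index theorem for families. The examples below are found through (c).
\end{rem}

The statement one would most like is that the hypothesis can be dropped when $X$ has special holonomy. Our two main theorems show that it cannot, even when the holonomy group is as large as possible.

\begin{thm}
\label{thmB}
There is a simply-connected Calabi--Yau\/ $4$-fold\/ $X,$ whose Ricci-flat K\"ahler metrics have holonomy $\SU(4),$ with the following properties:
\begin{itemize}
\item[{\bf(a)}] Some $\be\in K^{-1}(X)$ has $\chi(\be,\be)=\pm9$. Hence $\starU$ and\/ $(*)$ fail.
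\item[{\bf(b)}] For every $d\in\Z$ there is a Chern character $v$ such that, for every polarization, $\M_v^{\rm st}=\M_v^{\rm ss}$ is a projective scheme of virtual dimension $d$ which is not orientable. In fact its virtual canonical line bundle is nontrivial. In particular, $\M$ is not orientable.
\item[{\bf(c)}] For some Ricci-flat K\"ahler metric on $X$ and some principal\/ $\U(r)$-bundle $P\ra X,$ the instanton moduli space $\M_P^{\Spin(7)}$ is not orientable.
\end{itemize}
\end{thm}

\begin{thm}
\label{thmC}
There is a compact\/ $8$-manifold\/ $M$ with holonomy $\Spin(7)$ for which\/ $\starU$ and\/ $(*)$ fail. Hence $\B_P$ is not orientable for any principal\/ $\U(m)$- or\/ $\SU(m)$-bundle $P\ra M$ with\/ $m\ge4$.
\end{thm}

\begin{rem}
{\bf(i)} These theorems answer both halves of \cite[Rem.~1.11(iii)]{JoUp}, and show that the answer to the first part of \cite[Question 13.3]{JoUp} can be no. They also show that \cite[Cor.s 1.12 \& 1.17]{CGJ}, whose proofs were known to be incorrect, are false as stated. Neither manifold has a flag structure in the sense of \cite[\S10.2]{JoUp}.
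\smallskip

\noindent{\bf(ii)} The 4-fold in Theorem \ref{thmB} is the crepant resolution of the quotient of a hyperk\"ahler 4-fold of Kummer type by an antisymplectic involution. Such resolutions were studied by Camere--Garbagnati--Mongardi \cite{CGM}. What matters here is the choice of involution, which uses complex multiplication, and which exchanges two intersecting divisors. Our sheaves are supported on the image of these divisors. The closest earlier work is Karpov's noncompact example \cite{Karp}. It too uses objects supported on a singular divisor built from an elliptic curve with complex multiplication.
\smallskip

\noindent{\bf(iii)} Theorem \ref{thmC} uses Joyce's construction \cite{Joyc} of $\Spin(7)$-manifolds from Calabi--Yau 4-orbifolds. Our orbifold is modelled on his complete intersections in $\CP^6_{3,3,3,3,4,4,4}$, with the two quartics made reducible.
\smallskip

\noindent{\bf(iv)} Two questions are not settled here. We do not know whether the failure of $\starU$ on a Calabi--Yau 4-fold {\it always\/} makes $\M$ non-orientable, since a class in $K^{-1}(X)$ need not come from an algebraic family. Also, in Theorem \ref{thmC} we do not construct instantons on $M$ along which the orientation reverses.
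\end{rem}

Section \ref{s2} gives background material. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in \S\ref{s3}, \S\ref{s4} and \S\ref{s5}.

\section{Background on orientations and K-theory}
\label{s2}

\subsection{Orientations of moduli spaces}
\label{s21}

We follow \cite[\S12--\S13]{JoUp}.

\begin{dfn}
Let $X$ be a compact connected spin Riemannian 8-manifold, and $P\ra X$ a principal $G$-bundle. In dimension 8 the positive Dirac operator $\slashed D^+$ is real. The determinants of the twisted operators $\slashed D^+\ot\ad(P)$ form a real line bundle on $\B_P$. Write $O_P\ra\B_P$ for its $\Z_2$-bundle of orientations. We call $\B_P$ {\it orientable\/} if $O_P$ is trivial. If $X$ has a $\Spin(7)$-structure, the orientation bundle of $\M_P^{\Spin(7)}$ is the restriction of $O_P$.
\end{dfn}

\begin{dfn}
Let $X$ be a Calabi--Yau 4-fold. The {\it virtual canonical line bundle\/} of $\M$, or of $\M_v^{\rm st}$, has fibre $\det\RHom(F,F)$ at $F$. Serre duality trivializes its square. An {\it orientation\/} is a trivialization of the line bundle which squares to this one. The virtual dimension of $\M_v^{\rm st}$ is $2-\chi(F,F)$.
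\end{dfn}

The next result is \cite[Th.~1.15]{CGJ}, in the form \cite[Th.~13.5(g)]{JoUp}. It is not affected by the error in \cite{CGJ}.

\begin{thm}
\label{thmCGJ}
Let\/ $X$ be a Calabi--Yau\/ $4$-fold. If\/ $\B_P$ is orientable for all principal\/ $\U(m)$-bundles $P\ra X$ and all\/ $m,$ then $\M$ is orientable.
\end{thm}

\subsection{\texorpdfstring{The Euler form on $K^{-1}(X)$}{The Euler form on odd K-theory}}
\label{s22}

\begin{dfn}
Let $X$ be a compact connected spin 8-manifold. Write $S^1=\R/\Z$, and let $\theta$ generate $H^1(S^1,\Z)$. We identify $K^{-1}(X)$ with the kernel of restriction $K^0(X\t S^1)\ra K^0(X\t\{0\})$. Each $\xi\in K^0(X\t S^1)$ is then uniquely the sum of a class pulled back from $X$ and a class $\be(\xi)\in K^{-1}(X)$.

For $\be\in K^{-1}(X)$ define $\ka_k(\be)\in H^{2k-1}(X,\Z)$ by $c_k(\be)=\ka_k(\be)\cup\theta$. As $\theta^2=0$, each $\ka_k$ is additive, and
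\[
\ch(\be)=\bigl(\ka_1-\ka_2+\tfrac12\ka_3-\tfrac16\ka_4\bigr)\cup\theta.
\]
With $p_1,p_2:X\t S^1\t S^1\ra X\t S^1$ the projections, the {\it Euler form\/} is
\[
\chi(\be,\be')=\int_{X\t S^1\t S^1}\hat A(X)\,\ch\bigl(p_1^*\be^\vee\ot p_2^*\be'\bigr).
\]
It is an integer by the index theorem. It is symmetric, since exchanging the circles changes the sign of the integral, and so does dualizing the K-theory class. Classes pulled back from $X$ contribute nothing to such an integral, so
\begin{equation}
\int_{X\t S^1\t S^1}\hat A(X)\,\ch\bigl(p_1^*\xi^\vee\ot p_2^*\xi\bigr)=\chi\bigl(\be(\xi),\be(\xi)\bigr).
\label{eqchi}
\end{equation}
\end{dfn}

\begin{prop}
\label{propK}
{\bf(a)} If\/ $\be\in K^{-1}(X)$ and\/ $\al=\ka_2(\be),$ then
\[
\chi(\be,\be)\equiv\textstyle\int_X\bar\al\cup\Sq^2(\bar\al)\mod 2.
\]

\noindent{\bf(b)} A class $\al\in H^3(X,\Z)$ is $\ka_2(\be)$ for some $\be$ if and only if\/ $\Sq^2(\bar\al)$ lifts to $H^5(X,\Z)$. In this case we can choose $\be$ with\/ $\ka_1(\be)=0$.
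\end{prop}

\begin{proof}
Wu's formula $\Sq^2\bar c_2=\bar c_3+\bar c_1\bar c_2$ gives $\Sq^2\bar\ka_2=\bar\ka_3$. Write $\be=\be_1+\be'$ with $\be_1=[\det\be]-1$. Then $\ka_1(\be')=0$, and $\ka_k(\be')=\ka_k(\be)$ for $k\ge2$. The formula for $\ch$ gives $\chi(\be_1,\be_1)=0$ and $\chi(\be',\be')=\pm\int_X\ka_2\cup\ka_3$. As $\chi$ is symmetric, $\chi(\be,\be)\equiv\chi(\be',\be')$ mod 2. This proves (a), and the `only if' part and last sentence of (b).

For the converse, use the Atiyah--Hirzebruch spectral sequence for $K^*(X)$. The differential $d_3\al$ is the integral Bockstein of $\Sq^2(\bar\al)$, which vanishes exactly when $\Sq^2(\bar\al)$ lifts. All differentials have torsion image and $H^8(X,\Z)=\Z$, so $d_5\al=0$. Thus $\al$ is the leading term of a class $\be$ of filtration 3, and this leading term is $\pm\ka_2(\be)$.
\end{proof}

\subsection{Line bundles on the torus}
\label{s23}

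The following is a standard property of Real line bundles. Write $\tau(s,t)=(t,s)$.

\begin{lem}
\label{lemtorus}
Let\/ $\La\ra S^1\t S^1$ be a complex line bundle, and\/ $B:\La\ot\tau^*\La\ra\C$ a continuous nondegenerate pairing with\/ $B_{(s,t)}(v,w)=B_{(t,s)}(w,v)$. Then the $\Z_2$-bundle $\{v\in\La_{(s,s)}:B(v,v)=1\}$ over the diagonal is trivial if and only if\/ $\deg\La$ is even.
\end{lem}

\begin{proof}
Define $q:S^1\t[0,1]\ra S^1\t S^1$ by $q(s,r)=(s,s+r)$. Then $\tau q(s,r)=q(s+r,1-r)$. Choose a nonvanishing section $e$ of $q^*\La$, and set
\[
h(s,r)=B\bigl(e(s,r),e(s+r,1-r)\bigr)\in\C^*.
\]
The winding number of $h(\cdot,r)$ is independent of $r$. It is even, because $h(s+\frac12,\frac12)=h(s,\frac12)$. Write $e(s,1)=\psi(s)e(s,0)$, so that $\psi$ has winding number $\pm\deg\La$. Then $h(s,0)=\psi(s)B(e(s,0),e(s,0))$. Hence the winding number of $B(e(s,0),e(s,0))$ is congruent to $\deg\La$ mod 2. The $\Z_2$-bundle is trivial exactly when this function has a continuous square root.
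\end{proof}

\section{Proof of Theorem \ref{thmA}}
\label{s3}

Let $P\ra X$ be a principal $\U(m)$- or $\SU(m)$-bundle. A loop in $\B_P$ is given by a Hermitian vector bundle $V\ra X\t S^1$, with a connection on each $V_s=V\vert_{X\t\{s\}}$, where $V_0$ is associated to $P$. In the $\SU(m)$ case $\det V$ is trivialized.

\begin{prop}
\label{propmon}
$O_P$ is trivial along this loop if and only if\/ $\chi(\be(V),\be(V))$ is even.
\end{prop}

\begin{proof}
Let $\La\ra S^1\t S^1$ be the determinant line bundle of the family of operators $\slashed D^+\ot\Hom(V_s,V_t)$. By the index theorem for families and \eqref{eqchi}, $\deg\La=\chi(\be(V),\be(V))$.

As $\slashed D^+$ is real, the map $\varphi\mapsto-\varphi^*$ induces antilinear isomorphisms $\jmath:\La_{(s,t)}\ra\La_{(t,s)}$ with $\jmath^2=\id$. Over the diagonal, the fixed set of $\jmath$ is the real determinant line of $\slashed D^+\ot\mathfrak u(V_s)$. Choose a $\jmath$-invariant Hermitian metric on $\La$, and put $B(v,w)=\langle v,\jmath w\rangle$. Then $B$ satisfies the hypotheses of Lemma \ref{lemtorus}, and the solutions of $B(v,v)=1$ are the two unit vectors of the real determinant line. This proves the $\U(m)$ case. For $\SU(m)$, note that $\mathfrak u(V_s)=\mathfrak{su}(V_s)\op\R$, and the trivial summand does not affect the monodromy.
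\end{proof}

We now prove Theorem \ref{thmA}. Parts (c) and (d) are equivalent by Proposition \ref{propK}. Proposition \ref{propmon} shows that (c) implies (a), and (a) trivially implies (b).

Suppose (c) fails, and let $P$ be as in (b), with associated vector bundle $V_0$. By Proposition \ref{propK} there is $\be$ with $\ka_1(\be)=0$ and $\chi(\be,\be)$ odd. The maps $B\U(m)\ra B\U$ and $B\SU(m)\ra B\SU$ are $(2m+1)$-connected, and $m\ge4$. So $[V_0]+\be$ is represented by a bundle $V\ra X\t S^1$ with the same structure group as $P$, and with $V\vert_{X\t\{0\}}\cong V_0$. This gives a loop in $\B_P$, along which $O_P$ is nontrivial by Proposition \ref{propmon}. Thus (b) implies (c). The last sentence of the theorem follows from Theorem \ref{thmCGJ}.\qed

\begin{ex}
\label{exG2}
Let $X=G_2/\SO(4)$. It is a quaternionic K\"ahler 8-manifold, and so is spin \cite{Sala}. The two groups have equal rank, so $X$ has no rational cohomology in odd degrees. Hence $K^{-1}(X)$ is finite, $\chi=0$, and $\starU$ holds.

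By Borel--Hirzebruch \cite[\S17.3]{BoHi}, $H^*(X,\Z_2)=\Z_2[u_2,u_3]/(u_2^3+u_3^2,u_2^2u_3)$ with $\deg u_k=k$, so $u_2^4\ne0$. Let $\al\in H^3(X,\Z)$ be the Bockstein of $u_2$, so that $\bar\al=\Sq^1u_2$. Since $X$ is spin, $0=\Sq^2(u_2^3)=u_2^4+u_2\bar\al^2$. Since $X$ is oriented,
\[
0=\Sq^1(u_2\Sq^2\bar\al)=\bar\al\Sq^2\bar\al+u_2\Sq^3\bar\al=\bar\al\Sq^2\bar\al+u_2\bar\al^2.
\]
Hence $\bar\al\Sq^2\bar\al=u_2^4\ne0$, and $(*)$ fails.
\end{ex}

\section{Proof of Theorem \ref{thmB}}
\label{s4}

\subsection{A moduli space of sheaves on an abelian surface}
\label{s41}

Let $\phi=\sqrt{-2}$ and $E=\C/\Z[\phi]$. Let $A=E\t E$, with coordinates $(x,y)$ and involution $\varrho(x,y)=(y,x)$. Write $\cP=\cO(\Delta-E\t0-0\t E)$ for the Poincar\'e bundle on $E\t E$, and $\cP_b=\cP\vert_{\{b\}\t E}$. Set $L=(\phi\t\id)^*\cP$. Then $L\vert_{\{a\}\t E}=\cP_{\phi a}$. As the dual isogeny of $\phi$ is $-\phi$, we have
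\[
\varrho^*L\cong L^{-1}.
\]
There are three families of elliptic curves in $A$,
\[
E_1(a)=\{x=a\},\qquad E_2(a)=\{y=a\},\qquad E_3(a)=\{x+y+a=0\},
\]
with classes $e_1,e_2,e_3$ satisfying $e_k^2=0$, and $e_k\cdot e_l=1$ for $k\ne l$. The N\'eron--Severi group is $\Z e_1\op\Z e_2\op\mathrm{End}(E)$, and has basis $e_1,e_2,e_3,L$, with $L\cdot e_k=0$ and $L^2=-4$. The class $h=e_1+e_2+e_3$ is ample, with $h^2=6$.

For any polarization, a 1-dimensional sheaf $F$ with $\chi(F)=1$ is semistable if and only if it is stable, and this holds if and only if
\begin{equation}
\chi(F')\le0\quad\text{for all subsheaves } F'\subsetneq F.
\label{eqstab}
\end{equation}
Let $\cJ$ be the moduli space of stable 1-dimensional sheaves on $A$ with $c_1=h$ and $\chi=1$. The Mukai vector $(0,h,1)$ is primitive and positive with square 6, so Yoshioka \cite[Th.s 0.1 \& 0.2]{Yosh} gives the following.

\begin{thm}
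$\cJ$ is a smooth projective $8$-fold. Up to a translation, its Albanese map $\mathfrak a:\cJ\ra A\t\hat A$ is $F\mapsto(\det\Phi(F),\det F),$ where $\Phi$ is the Fourier--Mukai transform. The fibres of\/ $\mathfrak a$ are irreducible holomorphic symplectic\/ $4$-folds.
\end{thm}

The fibres are the Lagrangian fibrations of Kummer type studied by Debarre \cite{Deba}.

\begin{lem}
The formula $\io(F)=\varrho^*F\ot L$ defines an involution of\/ $\cJ$.
\end{lem}

\begin{proof}
We have $\io^2=\id$ as $\varrho^*L\ot L\cong\cO_A$, and $\varrho^*$ preserves $\cJ$. For $F'\subseteq F\in\cJ$ we have $\chi(F'\ot L)=\chi(F')+c_1(F')\cdot L$. So by \eqref{eqstab} it is enough to show that $c_1(F')\cdot L=0$.

The classes $c_1(F')$ and $h-c_1(F')$ are effective or zero, and one of them, say $\eta$, has $0\le\eta\cdot h\le3$. Write $\eta=\eta_0+kL$, with $k\in\Z$ and $\eta_0$ in the span of $e_1,e_2,e_3$. Effective classes on $A$ have nonnegative square, so the Hodge index theorem gives
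\[
0\le\eta^2=\eta_0^2-4k^2\le\tfrac16(\eta\cdot h)^2-4k^2\le\tfrac32-4k^2.
\]
Hence $k=0$, so $\eta\cdot L=0$. As $h\cdot L=0$, the lemma follows.
\end{proof}

\subsection{Two divisors exchanged by the involution}
\label{s42}

Write $J_k^d$ for the moduli space of degree $d$ line bundles on the curves $E_k(a)$, for varying $a$. It is isomorphic to $E\t E$, and has a universal family. For $k=1,2$, let $\cD_k\subset\cJ$ be the set of sheaves having a subsheaf in $J_k^0$. Then $\io(\cD_1)=\cD_2$. We describe these sets by extensions, as is usual for Brill--Noether loci in symplectic moduli spaces; compare Markman \cite{Mark}.

\begin{prop}
\label{propD}
$\cD_1$ is a smooth divisor in $\cJ,$ and is a $\CP^1$-bundle over $J_1^0\t J_2^0\t J_3^1$. It meets $\cD_2$ transversely along a section $\cS$ of this bundle. The point\/ $(G_1,G_2,F_3)$ of\/ $\cS$ is a sheaf containing $G_1\op G_2$ with quotient\/ $F_3,$ and the line bundle $\cO(\cD_2)\vert_\cS$ is
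\begin{equation}
\Ext^1(G_2,G_1)\ot\Ext^1(F_3,G_2)\ot\Ext^1(F_3,G_1)^*.
\label{eqN}
\end{equation}
\end{prop}

\begin{proof}
Consider an exact sequence $0\ra G\ra F\ra Q\ra0$ of 1-dimensional sheaves, with $G\in J_k^0$ and $\chi(Q)=1$. We claim that $F$ is stable if and only if $Q$ is stable and the sequence does not split. The `only if' is immediate from \eqref{eqstab}. For the converse, let $F'\subsetneq F$. If the image of $F'$ in $Q$ is a proper subsheaf then $\chi(F')\le0$. Otherwise $F'\cap G$ is neither $0$ nor $G$, so $\chi(F'\cap G)\le-1$, and again $\chi(F')\le0$.

Next let $Q$ be stable with $c_1=e_2+e_3$ and $\chi=1$. As $e_2+e_3$ is a principal polarization, $Q$ is supported on a nodal curve $E_2(a_2)\cup E_3(a_3)$. Hence $Q$ is an extension $0\ra G_2\ra Q\ra F_3\ra0$ with $G_2\in J_2^d$ and $F_3\in J_3^{1-d}$. Stability forces $d\le0$, and the extension to be nonsplit. The nonsplit extension is unique, as $\Ext^1(F_3,G_2)\cong\C$. It is a line bundle on the nodal curve, and contains $F_3(-p)$, where $p$ is the node. As $\chi(F_3(-p))=-d$, we get $d=0$. So by the claim, such $Q$ correspond to pairs $(G_2,F_3)\in J_2^0\t J_3^1$.

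It follows that $\cD_1$ consists of the nonsplit extensions of such sheaves $Q$ by sheaves $G_1\in J_1^0$. Between pure 1-dimensional sheaves whose supports have no common component, $\Hom$ and $\Ext^2$ vanish. So we have an exact sequence
\begin{equation}
0\ra\Ext^1(F_3,G_1)\ra\Ext^1(Q,G_1)\ra\Ext^1(G_2,G_1)\ra0,
\label{eqext}
\end{equation}
whose terms have dimensions $1,2,1$. Thus $\cD_1$ is the image of the $\CP^1$-bundle $\mathbb P(\Ext^1(Q,G_1))$ over $J_1^0\t J_2^0\t J_3^1$, which has dimension 7. The map to $\cJ$ is injective, since the filtration of $F$ with quotients $G_1,G_2,F_3$ is determined by the components of the support. It is an immersion, since $\Hom(G_1,Q)=\Hom(G_2,F_3)=0$, so that the filtration of a fixed $F$ has no first order deformations.

A sheaf $F\in\cD_1$ lies in $\cD_2$ exactly when $G_2\hookrightarrow Q$ lifts to $F$, that is, when its class lies in the line $\Ext^1(F_3,G_1)$ in \eqref{eqext}. This defines the section $\cS$. The same argument works to first order. If a deformation $F_\varepsilon$ over $\C[\varepsilon]/(\varepsilon^2)$ is tangent to both $\cD_1$ and $\cD_2$, then it contains a flat deformation $G'_\varepsilon$ of the lift of $G_2$. This maps to zero in $F_{3,\varepsilon}$, and so maps isomorphically to $G_{2,\varepsilon}$. Hence $F_\varepsilon$ is tangent to $\cS$, and the intersection is transverse.

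Finally, $\cO(\cD_2)\vert_\cS$ is the normal bundle of $\cS$ in $\cD_1$, which is the bundle of homomorphisms from the first term of \eqref{eqext} to the third. In the universal extension $Q$, the subsheaf is $G_2\ot\Ext^1(F_3,G_2)^*$. This gives \eqref{eqN}.
\end{proof}

We identify $E_1(a)$ with $E$ using $y$, and $E_2(a),E_3(a)$ with $E$ using $x$. Then $\cS\cong E^6$ has coordinates $a_k,b_k$ given by
\[
G_1=\cP_{b_1}\text{ on }E_1(a_1),\quad G_2=\cP_{b_2}\text{ on }E_2(a_2),\quad F_3=\cO(b_3)\text{ on }E_3(a_3).
\]
The involution acts on $\cS$ by $(G_1,G_2,F_3)\mapsto(\io G_2,\io G_1,\io F_3)$. In particular,
\begin{equation}
\io^*a_1=a_2,\qquad\io^*b_1=b_2+\phi a_2.
\label{eqiota}
\end{equation}
It preserves $a_3$, and for fixed $a_3$ it maps $b_3$ to $-b_3$ plus a constant. So we can choose $F_3$ with $\io F_3\cong F_3$, and taking $G_2=\io G_1$ gives a fixed point of $\io$ in $\cS$.

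\begin{dfn}
Let $W$ be the fibre of $\mathfrak a$ through this fixed point. As $W$ is simply-connected, $\mathfrak a\circ\io$ is constant on $W$, so $\io(W)=W$. Write $D_k=\cD_k\cap W$, $S=\cS\cap W$ and $\cN=\cO(D_2)\vert_S$. Write $a=a_1$ and $b=b_1$, regarded as maps $D_1\ra E$.
\end{dfn}

\begin{prop}
\label{propS}
$D_1,D_2$ are smooth divisors in $W$ meeting transversely in $S,$ and\/ $D_1$ is a $\CP^1$-bundle over $S$ with section $S$. The map $(a,b):S\ra E\t E$ is an isomorphism, and in these coordinates
\begin{equation}
\io(a,b)=\bigl(a,(1+\phi)a-b\bigr)+\text{\rm constant},\qquad
\cN\cong\cP^{\ot9}\ot a^*N_1\ot b^*N_2,
\label{eqS}
\end{equation}
for some line bundles $N_1,N_2$ on $E$.
\end{prop}

\begin{proof}
Write $\approx$ for equality up to an additive constant. Both components of $\mathfrak a$ are additive in exact sequences. We have $\det\Phi(\cO_p)=p$ for $p\in A$. Also $\det\Phi(\cO_{E_k(a)})$ is independent of $a$, since $\Phi(\cO_{E_k(a)})$ has rank zero, and translation only twists it by a line bundle. Hence on $\cS$
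\[
\det\Phi(F)\approx(b_2+b_3,\;b_1-b_3-a_3),\qquad\det F\approx(a_1-a_3,\;a_2-a_3).
\]
So $\mathfrak a\vert_\cS$ is a submersion. Also $\mathfrak a$ is constant on the fibres of the $\CP^1$-bundle $\cD_1$. This and Proposition \ref{propD} prove the first sentence. The surface $S$ is given by
\[
a_2\approx a_3\approx a,\qquad b_2\approx a-b,\qquad b_3\approx b-a,
\]
and the formula for $\io$ follows from \eqref{eqiota}.

Now fix $a$. The three curves meet at the points
\[
p_{12}=(a_1,a_2),\qquad p_{13}=(a_1,-a_1-a_3),\qquad p_{23}=(-a_2-a_3,a_2).
\]
For line bundles $F,G$ on two fixed curves meeting transversely at one point $p$, the line $\Ext^1(F,G)$ is $F^*\vert_p\ot G\vert_p$ tensored with a fixed line. So as $b_1,b_2,b_3$ vary, \eqref{eqN} is
\[
\bigl(G_1\vert_{p_{12}}\ot G_1^*\vert_{p_{13}}\bigr)\ot\bigl(G_2\vert_{p_{23}}\ot G_2^*\vert_{p_{12}}\bigr)\ot\bigl(F_3\vert_{p_{13}}\ot F_3^*\vert_{p_{23}}\bigr).
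\]
Put $s=a_1+a_2+a_3$. In the chosen coordinates on the three curves, the differences $p_{12}-p_{13}$, $p_{23}-p_{12}$, $p_{13}-p_{23}$ are $s,-s,s$. So this line bundle is $b_1^*\cP_s\ot b_2^*\cP_{-s}\ot b_3^*\cP_s$. On $\{a\}\t E\subset S$ we have $(b_1,b_2,b_3)\approx(b,-b,b)$, so it restricts to $\cP_{3s}$. As $3s\approx9a$, the seesaw principle gives the formula for $\cN$.
\end{proof}

\subsection{Construction of the Calabi--Yau 4-fold}
\label{s43}

Let $\om_W$ be the holomorphic symplectic form of $W$. Its restriction to $D_1$ is nonzero, as $\dim D_1>2$, and is pulled back from the base of the $\CP^1$-bundle. Hence $\om_W\vert_S\ne0$. By \eqref{eqS}, $\io$ acts on $H^{2,0}(S)$ by $-1$. So $\io^*\om_W=-\om_W$, and the fixed locus $Z\subset W$ of $\io$ is a nonempty smooth Lagrangian surface.

\begin{dfn}
Let $\ep:\tilde W\ra W$ be the blow-up along $Z$, with exceptional divisor $R$. Define $X=\tilde W/\io$, with projection $p:\tilde W\ra X$.
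\end{dfn}

The lift of $\io$ has fixed locus $R$, so $X$ is a smooth projective 4-fold. The invariant form $\ep^*\om_W^2$ has divisor $R$, so it descends to a trivialization of $K_X$. As $\tilde W$ is simply-connected and $\io$ has fixed points, $X$ is simply-connected. Also $H^{2,0}(X)=H^{2,0}(W)^\io=0$. By the decomposition theorem \cite{Beau}, the Ricci-flat K\"ahler metrics on $X$ have holonomy $\SU(4)$.

As $\io$ exchanges $D_1$ and $D_2$, the scheme $Z\cap D_1$ equals $Z\cap S$. This is the fixed locus of $\io\vert_S$, which is a smooth curve. Hence $\tilde D=\ep^*D_1$ is the blow-up of $D_1$ along this curve, and is smooth and irreducible. The map $\nu=p\vert_{\tilde D}:\tilde D\ra X$ is finite, and is birational onto a prime divisor $D\subset X$. If $\ell$ is a fibre of $D_1\ra S$ not meeting $Z$, then $D_1\cdot\ell=-2$ by adjunction and $D_2\cdot\ell=1$, so
\begin{equation}
D\cdot\nu_*\ell=(D_1+D_2)\cdot\ell=-1.
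\label{eqDl}
\end{equation}

\subsection{Proof of Theorem \ref{thmB}(a),(b)}
\label{s44}

Fix $k\in\Z$. For $t\in E$, let $\cG_t=b^*\bigl(\cP_t\ot\cO_E(k\cdot0)\bigr)$. This is a line bundle on $D_1$, which we regard as a sheaf on $W$. Define $\cF_t=p_*\ep^*\cG_t$. Using $\cP$, these sheaves form a flat family $\cF$ on $X\t E$. Let $\ga=\R/\Z\subset E$, and set $\be=\be(\cF\vert_{X\t\ga})\in K^{-1}(X)$.

\begin{prop}
\label{propnine}
$\chi(\be,\be)=\pm9$. Also $\chi(\cF_t,\cF_t)=3k^2+2c_1k+c_0$ for integers $c_0,c_1$ independent of\/ $k$.
\end{prop}

\begin{proof}
We compute $\RHom_X(\cF_s,\cF_t)$ in the K-theory of the parameter space $E\t E$ of pairs $(s,t)$. For a sheaf $\cG$ on $\tilde W$ we have $[p^*p_*\cG]=[\cG]+[\io^*\cG(-R)]$. Also $\ep^*\cG_t$ is the derived pullback, and $R\ep_*\cO=R\ep_*\cO(R)=\cO_W$. So by adjunction
\[
[\RHom_X(\cF_s,\cF_t)]=[\RHom_W(\cG_s,\cG_t)]+[\RHom_W(\io^*\cG_s,\cG_t)].
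\]
Resolving by line bundles, and using that $D_1,D_2$ meet transversely, this equals
\begin{equation}
\begin{split}
&\bigl[R\Gamma(D_1,b^*\cP_{t-s})\bigr]-\bigl[R\Gamma(D_1,b^*\cP_{t-s}\ot\cO(D_1))\bigr]\\
&\qquad-\bigl[R\Gamma\bigl(S,\io^*(\cG_s\vert_S)^{-1}\ot\cG_t\vert_S\ot\cN\bigr)\bigr].
\end{split}
\label{eqRHom}
\end{equation}
The Todd class of $X$ is $\hat A(X)$. So by Grothendieck--Riemann--Roch and \eqref{eqchi}, $\chi(\be,\be)$ is the degree of \eqref{eqRHom} on $\ga\t\ga$.

Write points of $E$ as $z_1+z_2\phi$ with $z_1,z_2\in\R/\Z$, and let $u=[dz_2]\in H^1(E,\Z)$. Then $c_1(\cP)\vert_{\ga\t E}=\pm\theta\cup u$. Also $\phi^*u=[dz_1]$, so $\int_E\phi^*u\cup u=\pm1$. Write $f=b^*[\mathrm{pt}]\in H^2(S,\Z)$.

The first two terms of \eqref{eqRHom} have degree zero on $\ga\t\ga$, as $b^*u\cup b^*u=0$. Since $S$ has Todd class 1, the third term has degree
\[
\pm\int_S\io^*b^*u\cup b^*u\cup\bigl(c_1(\cN)+kf-k\io^*f\bigr).
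\]
The terms involving $k$ vanish, as $b^*u\cup f=0$. By \eqref{eqS} we have $\io^*b^*u=a^*(u+\phi^*u)-b^*u$, and only the factor $\cP^{\ot9}$ of $\cN$ contributes. So the degree is
\[
\pm9\int_{E\t E}a^*(u+\phi^*u)\cup b^*u\cup c_1(\cP)=\pm9\int_E(u+\phi^*u)\cup u=\pm9.
\]

Next, $\chi(\cF_t,\cF_t)$ is the rank of \eqref{eqRHom}. The first two terms do not depend on $k$. The third has rank $-\frac12\bigl(c_1(\cN)+kf-k\io^*f\bigr)^2$. Here $f^2=0$ and $f\cdot\io^*f=\deg(1+\phi)=3$. By adjunction $\io^*\cN=\cO(D_1)\vert_S\cong\cN^{-1}$, so $c_1(\cN)\cdot(f-\io^*f)=2c_1(\cN)\cdot f$. This gives the second statement.
\end{proof}

Theorem \ref{thmB}(a) follows, by Theorem \ref{thmA}. For (b), let $\ell_1,\ldots,\ell_n\subset\tilde D$ be distinct fibres as in \eqref{eqDl}, with $n\ge0$, and let $I\subseteq\cO_{\tilde D}$ be the ideal sheaf of their union. Define a flat family $\cF'$ on $X\t E$ by $\cF'_t=\nu_*(\ep^*\cG_t\ot I)$.

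In K-theory, $\cF$ and $\cF'$ differ by the external products of the $\nu_*\cO_{\ell_j}$ with line bundles on $E$. These line bundles are trivial on $\ga$, so $\be(\cF'\vert_{X\t\ga})=\be$. By Riemann--Roch and \eqref{eqDl},
\[
\chi(\cF'_t,\cF'_t)=\chi(\cF_t,\cF_t)+2n\,D\cdot\nu_*\ell=\chi(\cF_t,\cF_t)-2n.
\]
By Proposition \ref{propnine}, $\chi(\cF_t,\cF_t)$ takes arbitrarily large values of both parities as $k$ varies. So given $d\in\Z$, we can choose $k,n$ with $2-\chi(\cF'_t,\cF'_t)=d$. Let $v=\ch(\cF'_t)$.

By \eqref{eqDl}, an effective divisor numerically equivalent to $D$ contains all the curves $\nu(\ell)$, and so equals $D$. Hence every pure sheaf with Chern character $v$ is a rank one torsion-free sheaf on the integral scheme $D$. Such a sheaf is stable for every polarization. So $\M_v^{\rm st}=\M_v^{\rm ss}$ is projective of virtual dimension $d$, and $\cF'$ defines a morphism $E\ra\M_v^{\rm st}$.

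Let $\La\ra E\t E$ be the line bundle $\det\RHom_X(\cF'_s,\cF'_t)$. The pullback of the virtual canonical line bundle to $E$ is $\La\vert_\Delta$. Serre duality gives a holomorphic nondegenerate pairing $B:\La\ot\tau^*\La\ra\cO$. The ratio $B_{(s,t)}(v,w)/B_{(t,s)}(w,v)$ is a holomorphic function on $E\t E$ which equals 1 on the diagonal, so it is identically 1. Thus Lemma \ref{lemtorus} applies to $\La\vert_{\ga\t\ga}$, which has degree $\chi(\be,\be)=\pm9$.

Suppose $\La\vert_\Delta$ had a nonvanishing holomorphic section $e$. Then $B(e,e)$ would be constant, and after rescaling $B(e,e)=1$. This contradicts Lemma \ref{lemtorus}. So $\La\vert_\Delta$ is nontrivial, and neither $\M_v^{\rm st}$ nor $\M$ is orientable. This proves~(b).

\subsection{Proof of Theorem \ref{thmB}(c)}
\label{s45}

We replace the $\cF_t$ by stable vector bundles, using kernels of evaluation maps, in the spirit of \cite{ELM,Reku}. Take $k=0$, and fix an ample line bundle $\cO(1)$ on $X$ with class $\om_0$. For $m\gg0$, all the $\cF_t(m)$ are globally generated and have no higher cohomology. Set
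\[
V_t=\ker\bigl(H^0(\cF_t(m))\ot\cO_X\ra\cF_t(m)\bigr).
\]
As $\nu$ is finite and $\tilde D$ is smooth, $\cF_t$ is Cohen--Macaulay of codimension 1. So $V_t$ is a vector bundle. It has $c_1(V_t)=-D$ and $H^0(V_t)=0$, and its rank $r$ tends to infinity with $m$.

\begin{lem}
\label{lemstable}
Let\/ $\Omega$ be a compact set of K\"ahler classes on $X$. If\/ $m\gg0$ then $V_t$ is slope stable for all\/ $t\in E$ and\/ $\om\in\Omega$.
\end{lem}

\begin{proof}
Write $\deg F=c_1(F)\cdot\om^3$. Effective divisors of bounded degree form a bounded family. So there are $c,C>0$ such that, for all $\om\in\Omega$, every nonzero effective divisor $D'$ has $\deg D'\ge c$, and has $h^0(\cO(D'))\le C$ if $\deg D'\le\deg D$.

Suppose $V'\subset V_t$ has rank $r'$ with $0<r'<r$, and $\deg V'\ge-\frac{r'}r\deg D$. Let $V''$ be the saturation of $V'$ in $\cO_X^r$, so that $\deg V'\le\deg V''\le0$. If $V''\ra\cF_t(m)$ were nonzero then its image would have first Chern class $D$. This would give $\deg V'\le\deg V''-\deg D\le-\deg D$, a contradiction. Hence $V''\subset V_t$, and $H^0(V'')=0$.

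The sheaf $Q=\cO_X^r/V''$ is therefore torsion-free and globally generated, of rank $r-r'$, with $h^0(Q)\ge r$. Any $r-r'-1$ general sections of $Q$ are independent outside codimension 2. So their cokernel is torsion-free of rank one, and embeds in $\det Q$. Hence $h^0(\det Q)\ge r'+1\ge2$, and $\det Q=\cO(D')$ for a nonzero effective divisor $D'$. We have $\deg D'=-\deg V''\le\frac{r'}r\deg D$. It follows that $r'<C$, and then $c\le\frac Cr\deg D$. This is impossible for large $r$.
\end{proof}

By \eqref{eqDl}, $D$ is effective and not ample, so $X$ has Picard rank at least 2. Choose a line bundle $N$, not numerically trivial, with $N\cdot\om_0^3=0$. Then $N^2\cdot\om_0^2<0$ by the Hodge index theorem. So for small $\delta>0$, the segment $\Omega=\om_0+[-\delta,\delta]N$ consists of K\"ahler classes, and $N\cdot\om^3$ has opposite signs at its two ends. For $m\gg0$ the same is true of $(rN-D)\cdot\om^3$. So by Lemma \ref{lemstable} there is $\om\in\Omega$ for which all the $V_t\ot N$ are slope stable of degree zero.

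Give $X$ the Ricci-flat K\"ahler metric in the class $\om$. By Uhlenbeck--Yau \cite{UhYa}, each $V_t\ot N$ has an irreducible unitary connection whose curvature is primitive of type $(1,1)$. It is unique up to gauge, and depends continuously on $t$. Such connections are $\Spin(7)$-instantons. So $t\in\ga$ gives a loop in $\M_P^{\Spin(7)}$ for a principal $\U(r)$-bundle $P$.

The bundle formed by the spaces $H^0(\cF_t(m))$ is trivial over $\ga$. So the class of this loop in $K^{-1}(X)$ is $\be'=-\be\ot\cO(m)\ot N$, and $\chi(\be',\be')=\chi(\be,\be)$ is odd. By Proposition \ref{propmon}, $O_P$ is nontrivial along the loop. This completes the proof of Theorem \ref{thmB}.\qed

\section{Proof of Theorem \ref{thmC}}
\label{s5}

\subsection{Spin(7)-manifolds from Calabi--Yau 4-orbifolds}
\label{s51}

We use the following result of Joyce \cite[Cond.~5.1 \& Th.~5.14]{Joyc}.

\begin{thm}
\label{thmJoyce}
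Let\/ $Y$ be a compact complex\/ $4$-orbifold with\/ $c_1(Y)=0$ which admits K\"ahler metrics. Suppose its singular set is finite and nonempty, each point being modelled on $\C^4/\langle i\rangle,$ and is the fixed set of an antiholomorphic involution $\si$ of\/ $Y$. Suppose also that the smooth locus $Y^\circ$ is simply-connected, and\/ $h^{2,0}(Y)=0$. Then the singular points of\/ $Y/\si$ can be resolved to give a compact\/ $8$-manifold\/ $M$ with holonomy $\Spin(7)$. It contains an open set diffeomorphic to $Y^\circ/\si$.
\end{thm}

\subsection{Construction of the orbifold}
\label{s52}

Define an antilinear map $j:\C^4\ra\C^4$ by $j(x_0,x_1,x_2,x_3)=(\bar x_1,-\bar x_0,\bar x_3,-\bar x_2)$. It acts freely on $\CP^3$. For $k=0,1,2,3$ write $k'=1,0,3,2$ respectively. Let $g$ be a general quadratic form on $\C^4$, and put $g'(x)=\overline{g(jx)}$. The pairs $(g,g')$ are Zariski dense among all pairs of quadratic forms. So the six surfaces $\{x_k=0\}$, $\{g=0\}$, $\{g'=0\}$ in $\CP^3$ are smooth, with normal crossings. The quartics
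\[
P_1=x_0x_1x_2x_3,\qquad P_2=g\,g'
\]
satisfy $P_l(jx)=\overline{P_l(x)}$. The curve $\Sigma=\{P_1=P_2=0\}$ is a nodal union of eight conics.

Choose real cubic forms $f_1,f_2$ in $y_0,y_1,y_2$, defining smooth curves in $\CP^2$, such that $C=\{f_1=0\}$ has connected real locus, and $\{f_1=f_2=0\}$ consists of nine distinct real points. To do this, take nine distinct real points of $C$ which sum to zero in the group law based at a real flex, and let $f_2$ be a general real cubic through them. Neither $0$ nor $\infty$ is a critical value of $f_1/f_2$. So after multiplying $f_1$ by a general real constant, the rational functions $f_1/f_2$ and $P_1/P_2$ have no common critical value in $\CP^1$.

\begin{dfn}
Let $(\C^*)^2$ act on $(\C^5\setminus0)\t(\C^3\setminus0)$, with coordinates $(x_0,\ldots,x_3,\la;y_0,y_1,y_2)$, where the $x_k$, $\la$ and $y_k$ have weights $(1,0)$, $(4,-3)$ and $(0,1)$. The quotient is a projective $\CP^4_{1,1,1,1,4}$-bundle over $\CP^2$. In it define
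\[
Y_0=\bigl\{\la f_1(y)=P_1(x),\;\>\la f_2(y)=P_2(x)\bigr\},
\]
with the antiholomorphic involution $\si(x,\la;y)=(jx,\bar\la;\bar y)$.
\end{dfn}

The fibres of $Y_0\ra\CP^2$ are connected, and away from the nine points they are the quartic surfaces $\{f_2P_1=f_1P_2\}$. The weights of the coordinates sum to $(8,0)$, as do the weights of the two equations. So $Y_0$ is a connected 4-fold with trivial canonical bundle. Its local structure is as follows.
\begin{itemize}
\item[(i)] If $x=0$ then $f_1=f_2=0$. This gives nine points. Near each of them we set $\la=1$ and solve for $y$ in terms of $x$, so $Y_0$ is modelled on $\C^4/\langle i\rangle$. These points are real, and are the only fixed points of $\si$.
\item[(ii)] If $x\ne0$ and $\la\ne0$ then $Y_0$ is smooth. Where $f_1=f_2=0$ this holds because $df_1,df_2$ are independent. Elsewhere $Y_0$ is locally $\{f_1/f_2=P_1/P_2\}\subset\CP^3\t\CP^2$, and there are no common critical values.
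\item[(iii)] If $\la=0$ then $x\in\Sigma$. Over smooth points of $\Sigma$, $dP_1$ and $dP_2$ are independent, so $Y_0$ is smooth. Over a node of $\Sigma$, exactly three of the six surfaces meet. One equation then eliminates a coordinate, and the other becomes $\la f_1=x_kx_l$ or $\la f_2=gg'$, up to a unit. So over each node, $Y_0$ has a curve of transverse ordinary double points.
\end{itemize}

For $k=0,\ldots,3$ define Weil divisors in $Y_0$ by
\[
B_k=\{\la=x_k=g=0\}\amalg\{\la=x_{k'}=g'=0\}.
\]
Each $B_k$ is $\si$-invariant and misses the nine points. Each curve in (iii) lies on exactly two of the $B_k$. Locally these are $\{\la=x_k=0\}$ and $\{\la=x_l=0\}$, or $\{\la=g=0\}$ and $\{\la=g'=0\}$. Blowing up either of them gives a small resolution along the curve, and blowing up a divisor changes nothing at smooth points.

\begin{dfn}
Let $Y\ra Y_0$ be the result of blowing up $B_0$, and then the strict transforms of $B_1,B_2,B_3$ in turn. The involution $\si$ lifts to $Y$.
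\end{dfn}

\begin{prop}
$(Y,\si)$ satisfies the hypotheses of Theorem\/ {\rm\ref{thmJoyce}}.
\end{prop}

\begin{proof}
By construction $Y$ is projective with trivial canonical bundle, and both its singular set and the fixed set of $\si$ are the nine points in (i).

Over a nonempty Zariski open set $U\subset\CP^2$, the map $Y^\circ\ra\CP^2$ is a bundle of smooth quartic surfaces. So $\pi_1(Y^\circ\vert_U)\cong\pi_1(U)$, and this group surjects onto $\pi_1(Y^\circ)$. If $x^*$ is a smooth point of $\Sigma$, then $y\mapsto(x^*,0;y)$ is a section of $Y^\circ\ra\CP^2$ defined on all of $\CP^2$. So the surjection factors through $\pi_1(\CP^2)$, and $Y^\circ$ is simply-connected.

A holomorphic 2-form on $Y$ is parallel for a Ricci-flat K\"ahler orbifold metric, by Bochner's argument. It vanishes at the singular points, as $i$ acts on $\La^{2,0}(\C^4)^*$ by $-1$. So it is zero, and $h^{2,0}(Y)=0$.
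\end{proof}

Let $M$ be a manifold with holonomy $\Spin(7)$ obtained from $(Y,\si)$ by Theorem \ref{thmJoyce}.

\subsection{Computation of the Steenrod square}
\label{s53}

Over the open set $\{f_2\ne0\}\subset\CP^2$ we can eliminate $\la$. There $Y_0$ is the pullback of the family $\{P_1=tP_2\}\subset\CP^3\t\C$ along the flat map $t=f_1/f_2$. The divisors $B_k$ are pulled back from this family, so $Y$ is the pullback of a small resolution of it.

The fibre of this resolution over $t=0$ is $F_0\cup\cdots\cup F_3$, where $F_k$ is the strict transform of the plane $\{x_k=0\}$. The $F_k$ are smooth, and $F_0,F_1$ meet transversely in a curve $\Gamma\cong\CP^1$, the strict transform of the line $\{x_0=x_1=0\}$. This only needs checking over the nodes, which have the form $tg=x_kx_l$. Blowing up $\{g=x_k=0\}$ gives a chart with coordinates $(g,w,x_l)$, where $x_k=gw$ and $t=wx_l$. In it $F_k=\{w=0\}$ and $F_l=\{x_l=0\}$. In the other chart, $F_l=\{t=0\}$ is smooth and $F_k$ does not appear.

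Write $C^\circ=C\setminus\{f_2=0\}$. Then $H_k=C^\circ\t F_k$ is a smooth locally closed hypersurface in $Y^\circ$. The involution $\si$ exchanges $H_0$ and $H_1$, covering complex conjugation on $C^\circ$, and $H_0,H_1$ meet transversely in $C^\circ\t\Gamma$. Let $d_k$ be the degree of the normal bundle of $H_k$ on the curves $\{y\}\t\Gamma$, for $k=0,1$. As $K_Y$ is trivial, adjunction gives $d_0+d_1=-2$. Applying $\si$ gives $d_0=d_1$. Hence
\[
d_0=-1.
\]

Since the real locus of $C$ is connected, complex conjugation exchanges the two elements of some basis of $H^1(C,\Z)$. Lifting one of them, we obtain $u\in H^1_c(C^\circ,\Z)$ with $\int_C\si^*u\cup u=\pm1$. Pull $u$ back to $H_0$. Write $i:H_0\ra Y^\circ$ for the inclusion and $e\in H^2(H_0,\Z)$ for the first Chern class of its normal bundle, and define
\[
\al_0=i_*(u)\in H^3_c(Y^\circ,\Z),\qquad\al_0'=i_*(u\cup e)\in H^5_c(Y^\circ,\Z).
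\]
We have $\Sq^2\bar u=0$ for degree reasons, and the normal bundle has total Stiefel--Whitney class $1+\bar e$. So Thom's formula gives $\Sq^2(\bar\al_0)=\bar\al_0'$.

Let $\pi:Y^\circ\ra Y^\circ/\si$ be the double cover. Define $\al\in H^3(M,\Z)$ and $\al'\in H^5(M,\Z)$ to be the transfers $\pi_*\al_0$ and $\pi_*\al_0'$, extended by zero to $M$. Steenrod squares commute with the transfer of a covering, so $\Sq^2(\bar\al)=\bar\al'$. In particular, $\Sq^2(\bar\al)$ has an integral lift. Modulo 2 we have
\begin{align*}
\int_M\bar\al\cup\Sq^2(\bar\al)&\equiv\int_{Y^\circ}(\al_0+\si^*\al_0)\cup\al_0'\\
&\equiv\int_{H_0}u\cup u\cup e^2+\int_{C^\circ\t\Gamma}\si^*u\cup u\cup e\\
&\equiv0+d_0\int_C\si^*u\cup u\equiv1.
\end{align*}
So $\starU$ fails for $M$, and hence so does $(*)$. The last sentence of Theorem \ref{thmC} follows from Theorem \ref{thmA}.\qed

\end{document}
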